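\documentclass[11pt,a4paper,leqno]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[hmargin=3cm,vmargin=3cm]{geometry}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb{R}}
\newcommand{\F}{\mathbb{F}}
\newcommand{\ve}{\varepsilon}
\newcommand{\la}{\lambda}
\newcommand{\cG}{\mathcal{G}}
\newcommand{\cH}{\mathcal{H}}
\newcommand{\cI}{\mathcal{I}}
\newcommand{\cY}{\mathcal{Y}}
\newcommand{\cZ}{\mathcal{Z}}
\DeclareMathOperator{\dv}{div}
\DeclareMathOperator{\Conf}{Conf}

\begin{document}

\title[The slightly supercritical problem in non-contractible domains]{Positive and sign-changing blowing-up solutions for the slightly supercritical problem in every non-contractible domain}
\author{Claude}
\date{Autonomous unpublished manuscript}

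\begin{abstract}
Let $\Omega$ be any smooth bounded domain in $\R^n$, $n\ge3$, which is not contractible. We prove that the problem
\[
-\Delta u=|u|^{\frac4{n-2}+\ve}u\ \text{ in }\Omega,\qquad u=0\ \text{ on }\partial\Omega
\]
has positive and sign-changing solutions for all small $\ve>0$, and that the number of solutions of each kind tends to infinity as $\ve\to0$. The solutions blow up at $m$ points, where $m$ is any sufficiently large integer. Their profile is, up to conformal maps, any non-degenerate solution of the critical equation in $\R^n$. No small hole, symmetry or genericity of the domain is required.
\end{abstract}

\maketitle

\section{Introduction}

Let $\Omega\subset\R^n$, $n\ge3$, be a smooth bounded domain (domains are always connected), and put $p=\frac{n+2}{n-2}$. This paper concerns the problem
\begin{equation}\label{P}
-\Delta u=|u|^{p-1+\ve}u\ \text{ in }\Omega,\qquad u=0\ \text{ on }\partial\Omega
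\end{equation}
for small $\ve>0$.

By Pohozaev's identity \cite{Po}, there is no nontrivial solution for $\ve\ge0$ when $\Omega$ is strictly star-shaped. For $\ve=0$, Coron \cite{Co} found a positive solution in domains with a small hole, and Bahri and Coron \cite{BC} found one whenever the reduced homology of $\Omega$ with coefficients in $\mathbb Z_2$ is not zero. A question of Rabinowitz, reported by Brezis \cite{Br}, asks whether nontrivial topology also gives existence above the critical exponent. Passaseo \cite{Pa} showed that it does not if $n\ge4$ and $p+\ve\ge\frac{n+1}{n-3}$. His examples leave the case of small $\ve$ undecided.

For small $\ve$, the known constructions rely on special features of the domain. In a domain with a small hole, del Pino, Felmer and Musso \cite{dfm} obtained positive solutions blowing up at two points, and D'Aprile \cite{DA} obtained them with any odd number $m\ge3$ of points; see also \cite{dfm1,PR}. Symmetric domains are treated in \cite{dfm2,MP,MRV}. Positive solutions with a single bubble do not exist \cite{BEGR}. We refer to \cite{MRV} for a recent account.

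The blow-up profiles in these constructions solve
\begin{equation}\label{limit}
-\Delta Q=|Q|^{p-1}Q,\qquad Q\in\mathcal D^{1,2}(\R^n),
\end{equation}
and have energy $E(Q)=\frac1n\int_{\R^n}|Q|^{p+1}$. Up to translations and dilations, the only positive solution of \eqref{limit} is
\[
U(y)=(n(n-2))^{\frac{n-2}4}(1+|y|^2)^{-\frac{n-2}2},
\]
see \cite{CGS}. A solution is \emph{non-degenerate} \cite{DKM} if the kernel of its linearization is generated by the conformal group. This holds for $U$ \cite{Rey}. By \cite{mw} it also holds, for each $n\geq3$, along a sequence of the sign-changing solutions built in \cite{dmpp}. Musso and Wei \cite{MW} used the latter as profiles and obtained the first sign-changing bubbling solutions of \eqref{P}. Their domain has a small hole, and their solutions blow up at two points.

We remove the small hole and keep only a topological assumption, which is weaker than that of Bahri and Coron. Borrowing a term from \cite{MW}, we call \emph{basic cell} a non-degenerate solution of \eqref{limit} which either equals $U$ or changes sign. Let
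\[
J_\ve(u)=\frac12\int_\Omega|\nabla u|^2-\frac1{p+1+\ve}\int_\Omega|u|^{p+1+\ve}.
\]
We say that solutions $u_\ve$ of \eqref{P}, defined for all small $\ve>0$, \emph{blow up with cells} $Q_1,\dots,Q_m$ if $J_\ve(u_\ve)\to\sum_iE(Q_i)$ and, uniformly in $\Omega$,
\begin{equation}\label{shape}
u_\ve(x)=\sum_{i=1}^m\la_i^{-\frac{n-2}2}\Big[V_i\Big(\frac{x-\xi_i}{\la_i}\Big)+o(1)\,U\Big(\frac{x-\xi_i}{\la_i}\Big)\Big]+O(\sqrt\ve).
\end{equation}
Here $\xi_i$, $\la_i$ and $V_i$ depend on $\ve$. The points $\xi_i$ stay away from each other and from $\partial\Omega$, the ratios $\la_i^{n-2}/\ve$ stay between positive constants, and $V_i$ stays in a compact family of conformal images of $Q_i$.

\begin{theorem}\label{main}
Let $\Omega\subset\R^n$, $n\ge3$, be a smooth bounded domain which is not contractible. There is an integer $k_0\ge1$, depending only on $\Omega$, with the following property. If $Q_1,\dots,Q_m$ are basic cells such that
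\begin{equation}\label{half}
\sum_{i\in I}E(Q_i)<\frac12\sum_{i=1}^mE(Q_i)\qquad\text{whenever }|I|\le k_0,
\end{equation}
then for all small $\ve>0$ Problem \eqref{P} has solutions $u_\ve$ which blow up with cells $Q_1,\dots,Q_m$. They are positive if every $Q_i$ equals $U$, and they change sign otherwise.
\end{theorem}

For equal cells, \eqref{half} just says that $m>2k_0$. Different values of $m$ give different limiting energies, so we obtain the following.

\begin{corollary}\label{cor}
Let $\Omega$ be as in Theorem \ref{main}. For every $N$ there is $\ve_N>0$ such that, for $0<\ve<\ve_N$, Problem \eqref{P} has at least $N$ positive solutions and at least $N$ pairs of sign-changing solutions.
\end{corollary}

Thus the question of Rabinowitz has an affirmative answer in every fixed domain for exponents close enough to $p$. Since a ball carries no nontrivial solution, no weaker condition on the homotopy type of $\Omega$ can suffice. The theorem includes acyclic domains with nontrivial fundamental group, which are not covered by \cite{BC}. Our solutions disappear at $\ve=0$, and we make no claim about that case or about infinitely many solutions for a fixed $\ve$.

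With a small hole, the same method reaches small values of $m$.

\begin{theorem}\label{hole}
Let $\Omega_0$ be a smooth bounded domain containing $0$. There is $\delta_0>0$ such that the following holds for every smooth domain $\Omega=\Omega_0\setminus\overline\omega$, where $\omega\subset B(0,\delta_0)$ is a nonempty smooth domain. Let $Q_1,\dots,Q_m$, $m\ge2$, be basic cells such that $\sum_{i\in I}E(Q_i)\ne\frac12\sum_{i=1}^mE(Q_i)$ whenever $|I|\ge2$. Then the conclusion of Theorem \ref{main} holds.
\end{theorem}

The condition on the cells is automatic if $m=2$, or if $m$ is odd and the cells are equal. Theorem \ref{hole} therefore contains the existence results of \cite{dfm,DA} quoted above, and that of \cite{MW} with the profiles understood up to conformal maps.

The proof starts from the reduction scheme of \cite{dfm,MW}. The main difficulty is to find a critical point of the reduced energy when nothing is known about the Green function. Bahri and Coron exploited the fact that the interaction of many bubbles in a compact set dominates their self-interaction. Here that fact gives the integer $k_0$ and, through \eqref{half}, compactness. We then take the largest number $k\le k_0$ for which the configurations with positive definite interaction matrix carry cohomology, and we attach a second point to each of the $k$ points. This produces a linking for $m$ bubbles. The cohomology is computed on the universal cover, which is why non-contractibility is enough.

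We mention some related work. Solutions of the planar Liouville equation with any number of bubbles in multiply connected domains were found in \cite{dKM}. Neves, Pistoia and Wang \cite{NPW} have recently realized every non-degenerate solution of \eqref{limit} as a one-point blow-up profile for the Brezis--Nirenberg problem when $n\ge5$. As in their paper, we use redundant conformal parameters and confine them to a regular sublevel set. The use of local Pohozaev identities in a reduction appears, for instance, in \cite{PWY}.

Section \ref{cells} describes the cells, and Section \ref{approx} introduces the approximate solution and the reduced energy. Section \ref{scheme} derives the theorems from four propositions, which are proved in Sections \ref{lin}--\ref{minmax}.

\section{The basic cells and their conformal parameters}\label{cells}

Write $f_\ve(s)=|s|^{p-1+\ve}s$ and $f=f_0$. We identify $\R^n\cup\{\infty\}$ with $S^n$ by stereographic projection, so that $SO(n+1)$ is a subgroup of the M\"obius group. A M\"obius map $g$ acts on functions in two dual ways:
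\[
(g\cdot v)(gy)=|\det Dg(y)|^{-\frac1{p+1}}v(y),\qquad (g\star z)(gy)=|\det Dg(y)|^{-\frac p{p+1}}z(y).
\]
The first action preserves \eqref{limit} and $E$, and $\int(g\star z)(g\cdot v)=\int zv$.

The Lie algebra $\mathfrak g$ of conformal vector fields is the direct sum of the constant fields, the multiples of $y$, and $\mathfrak{so}(n+1)$. Each $Y\in\mathfrak g$ is a polynomial of degree at most two, and
\begin{equation}\label{killing}
(Y(y)-Y(y'))\cdot(y-y')=\frac{\dv Y(y)+\dv Y(y')}{2n}\,|y-y'|^2 .
\end{equation}
We have $\frac d{ds}\big|_{s=0}e^{sY}\cdot v=-\Lambda_Yv$, where
\[
\Lambda_Yv=Y\cdot\nabla v+\frac{\dv Y}{p+1}\,v .
\]
Non-degeneracy of $Q$ means that the kernel of $L_Q=\Delta+f'(Q)$ in $\mathcal D^{1,2}(\R^n)$ is $\{\Lambda_YQ:Y\in\mathfrak g\}$. For $Q=U$ the constant fields and $y$ already generate the kernel.

By elliptic regularity on the sphere, $\hat Q=Q/U$ is a $C^2$ function on $S^n$, smooth where it does not vanish. For $R\in SO(n+1)$ we have $R\cdot Q=U\,\hat Q\circ R^{-1}$. Hence $V=R\cdot Q$ satisfies $|V|\le CU$ and $|\Lambda_YV|\le C_YU$. Define
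\[
q(V)=\int_{\R^n}f(V),\qquad \ell(V)=-\frac1{p+1}\int_{\R^n}|V|^{p+1}\log|V|,\qquad \kappa=\frac1{p+1}\int_{\R^n}|Q|^{p+1}.
\]
Note that $\kappa$ is a dimensional multiple of $E(Q)$. Integration by parts gives
\begin{equation}\label{var}
\frac d{ds}\Big|_{0}q(e^{sY}\cdot V)=\frac{\int f(V)\dv Y}{p+1},\qquad
\frac d{ds}\Big|_{0}\ell(e^{sY}\cdot V)=\frac{\int|V|^{p+1}\dv Y}{(p+1)^2}.
\end{equation}
The conformal image of $Q$ that appears in \eqref{shape} is selected by the function
\[
\Theta_Q(R)=\ell(R\cdot Q)-\kappa\log q(R\cdot Q).
\]

\begin{lemma}\label{K}
Let $Q$ be a sign-changing basic cell, let $(Z_a)$ be a basis of $\ker L_Q$, and let $m\ge1$. There is a compact connected set $K\subset SO(n+1)$, the closure of an open set with smooth boundary, with the following properties.
\begin{enumerate}
\item[(i)] We have $q(R\cdot Q)>0$ on $K$. The function $\Theta_Q$ is smooth near $K$, its oscillation on $K$ is at most $1/m$, and $\nabla\Theta_Q$ is a nonzero outer normal along $\partial K$.
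\item[(ii)] There are $z_a\in C_c^\infty(\R^n)$ with $\int z_aZ_b=\delta_{ab}$ such that the functions $R\star z_a$, $R\in K$, are supported in a fixed ball.
\end{enumerate}
\end{lemma}

\begin{proof}
Since $V=R\cdot Q$ is the Newtonian potential of $f(V)$, the number $q(R\cdot Q)$ is a fixed positive multiple of $\hat Q(R^{-1}\infty)$. In particular the set $\{q(R\cdot Q)>0\}$ is not empty. The function $U$ is a multiple of the $(n-2)$-th power of the chordal distance to $\infty$. Therefore, for some constants $c,c'$,
\[
\ell(R\cdot Q)=c-c'\int_{S^n}|\hat Q(\theta)|^{p+1}\log|\theta-R^{-1}\infty|\,d\theta .
\]
This is bounded, and it is smooth where $\hat Q(R^{-1}\infty)\ne0$. So $\Theta_Q$ is smooth on $\{q(R\cdot Q)>0\}$ and has compact sublevel sets. By Sard's theorem it has a regular value in $(\min\Theta_Q,\min\Theta_Q+1/m)$. We take for $K$ a component of the corresponding sublevel set.

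By unique continuation, the $Z_a$ are linearly independent on any ball. We may thus choose the $z_a$ with support in $\{Q<0\}$. The points $R^{-1}\infty$, $R\in K$, form a compact set disjoint from these supports, which gives (ii).
\end{proof}

For $Q=U$ we set $K=\{\mathrm{id}\}$, a manifold of dimension zero without boundary, and take any $z_a\in C_c^\infty(\R^n)$ dual to a basis of $\ker L_U$.

\section{First approximation and the reduced energy}\label{approx}

Let $\Gamma$ be the fundamental solution of $-\Delta$, let $G(x,x')=\Gamma(x-x')-H(x,x')$ be the Dirichlet Green function of $\Omega$, and let $\cG$ be the integral operator with kernel $G$. Put $d(x)=\operatorname{dist}(x,\partial\Omega)$. We write $\Conf_j(S)$ for the set of $j$-tuples of distinct points of $S$, and $[j]=\{1,\dots,j\}$.

Fix cells $Q_1,\dots,Q_m$, with the objects $\kappa_i$, $K_i$, $Z^i_a$, $z_a^i$ of Section \ref{cells}. Our parameters are
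\[
A=(\xi,t,R)\in X\times K,\qquad X=\Conf_m(\Omega)\times(0,\infty)^m,\qquad K=K_1\times\dots\times K_m .
\]
They determine $V_i$, $\la_i$, $S_i$ and $g_i$ by
\begin{equation}\label{lambda}
V_i=R_i\cdot Q_i,\qquad q(V_i)\la_i^{\frac{n-2}2}=\sqrt\ve\,t_i,\qquad S_i(y)=\xi_i+\la_iy,\qquad g_i=S_i\circ R_i .
\end{equation}
Until the end of Section \ref{nonlin}, $(\xi,t)$ ranges over a fixed compact subset of $X$, and all estimates are uniform in $A$ as $\ve\to0$. The approximate solution and the weight that measures errors are
\[
W=\sum_i\cG f(g_i\cdot Q_i),\qquad w=\sum_iS_i\cdot U,\qquad \|\phi\|_*=\sup_\Omega|\phi|/w .
\]
The function $W-\sum_ig_i\cdot Q_i$ is harmonic, so the maximum principle gives
\begin{equation}\label{W}
W=\sum_ig_i\cdot Q_i+O(\sqrt\ve),\qquad |W|\le Cw .
\end{equation}
We also have $w^\ve\le C$ and $\la_i^\ve\to1$.

\begin{lemma}\label{tail}
If $|h|\le w^p$, then $\|\cG h\|_*\le C$. If in addition $S_i^{-1}\star h\to0$ locally uniformly in $\R^n$ for each $i$ as $\ve\to0$, then $\|\cG h\|_*\to0$.
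\end{lemma}

\begin{proof}
Let $\zeta=(1+|y|)^{-n-1}$. Since $U^p\le C(1+|y|)^{-1}\zeta$, we have $|h|\le C\sum_iS_i\star\zeta$. Under the additional assumption, $C$ can be replaced by $o(1)$. Now use $0\le G\le\Gamma$ and $\Gamma*\zeta\le CU$.
\end{proof}

As in \cite{BLR}, let $M(\xi)$ be the symmetric matrix with entries
\[
M_{ii}=H(\xi_i,\xi_i),\qquad M_{ij}=-G(\xi_i,\xi_j)\quad(i\ne j).
\]
Let $\rho_I(\xi)$ be the least eigenvalue of its principal submatrix with indices in $I$. We set $\rho_I=-\infty$ if two points with indices in $I$ coincide, and $\rho_\emptyset=+\infty$. Each $\rho_I$ is continuous with values in the extended line, $\rho_{\{i\}}>0$, and $\rho_J\le\rho_I$ if $I\subset J$. The leading part of the energy will be $\Psi+\Theta$, where
\[
\Psi(\xi,t)=\frac12\langle M(\xi)t,t\rangle+\sum_i\kappa_i\log t_i,\qquad \Theta(R)=\sum_i\Theta_{Q_i}(R_i).
\]

The next lemma controls $M$ near the boundary. It is proved in the Appendix.

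\begin{lemma}\label{sphere}
There is $r>0$ such that, for all sufficiently small $d_0>0$, the set $\{d<2d_0\}$ is a tubular collar of $\partial\Omega$ and the following holds. Let $d(x)\le d_0$, and for a function $v$ put
\[
\mathcal B_xv=\nabla d(x)\cdot\nabla v(x)+\frac{n-2}{2(r+d(x))}\,v(x).
\]
Then $\mathcal B_xH(\cdot,x)<0$, and $\mathcal B_xG(\cdot,x')\ge0$ for all $x'\ne x$ with $d(x')\ge d(x)$.
\end{lemma}

We fix such a $d_0$ and define
\begin{equation}\label{k0}
D=\{x\in\Omega:d(x)\ge d_0\},\qquad k_0=\max\{k:\rho_{[k]}(\xi)\ge0\text{ for some }\xi\in D^k\}.
\end{equation}
The compact manifold $D$ is a deformation retract of $\Omega$. The integer $k_0$ is finite, because $\rho_{\{1,2\}}<0$ for any two sufficiently close points of $D$.

\section{Scheme of the proof}\label{scheme}

Put $z_{ia}=g_i\star z_a^i$. For small $\ve$ these functions are supported in $\Omega$ and satisfy $|z_{ia}|\le Cw^p$ and $|\int z_{ia}\phi|\le C\|\phi\|_*$. We first solve the projected problem $\mathcal F(u,c)=0$, where $u\in C(\overline\Omega)$, $c=(c_{ia})$ is a vector of constants, and
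\[
\mathcal F(u,c)=\Big(u-\cG\Big[f_\ve(u)+\sum_{i,a}c_{ia}z_{ia}\Big],\ \Big(\int_\Omega z_{ia}u-\int_{\R^n}z_a^iQ_i\Big)_{i,a}\Big).
\]
Both the source and the target of $\mathcal F$ carry the norm $\|u\|_*+|c|$.

\begin{proposition}\label{plin}
For small $\ve$ the operator $\mathcal F'(W,0)$ is invertible, and its inverse is bounded uniformly in $\ve$ and $A$.
\end{proposition}

\begin{proposition}\label{pnonlin}
For small $\ve$ there is a solution $(u_A,c_A)$ of $\mathcal F=0$, of class $C^1$ in $A$, with $\|u_A-W\|_*+|c_A|\to0$ as $\ve\to0$.
\end{proposition}

\begin{proposition}\label{pexp}
The function $\cI_\ve(A)=J_\ve(u_A)$ is of class $C^1$, and
\[
\ve^{-1}d\cI_\ve\to d(\Psi+\Theta)
\]
uniformly on compact subsets of $X\times K$. If $\ve$ is small and $d\cI_\ve(A)=0$, then $c_A=0$, so that $u_A$ solves \eqref{P}.
\end{proposition}

The domain's topology enters only in the last step.

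\begin{proposition}\label{pcrit}
Assume the hypotheses of Theorem \ref{main}, with $k_0$ given by \eqref{k0}, or those of Theorem \ref{hole}. There are a compact set $\mathcal N\subset X$ and $\gamma>0$ such that every $C^1$ function $\Phi$ on $\mathcal N\times K$ with $|d\Phi-d(\Psi+\Theta)|\le\gamma$ has an interior critical point.
\end{proposition}

\begin{proof}[Proof of Theorems \ref{main} and \ref{hole}]
For all small $\ve$, Proposition \ref{pcrit} applies to $\Phi=\cI_\ve/\ve$ and yields a solution $u=u_A$ of \eqref{P} with $A\in\mathcal N\times K$. Formula \eqref{shape} follows from \eqref{W} and Proposition \ref{pnonlin}. By dominated convergence in the rescaled variables,
\[
J_\ve(u)=\Big(\frac12-\frac1{p+1+\ve}\Big)\int_\Omega|u|^{p+1+\ve}\to\sum_iE(Q_i).
\]
If some $Q_i$ changes sign, then so does $u$, by \eqref{shape}. If all $Q_i=U$, then $W>0$, and the negative part of $u$ satisfies $u^-\le o(1)w$. Testing \eqref{P} with $u^-$ and using the inequalities of H\"older and Sobolev, we get
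\[
\int_\Omega|\nabla u^-|^2\le o(1)\int_\Omega w^{p-1}(u^-)^2\le o(1)\int_\Omega|\nabla u^-|^2 .
\]
Hence $u^-=0$, and $u>0$ by the strong maximum principle.
\end{proof}

\section{The linear problem: proof of Proposition \ref{plin}}\label{lin}

The operator
\[
\mathcal F'(W,0)(\phi,c)=\Big(\phi-\cG h,\ \Big(\int z_{ia}\phi\Big)_{i,a}\Big),\qquad h=f_\ve'(W)\phi+\sum c_{ia}z_{ia},
\]
is a compact perturbation of the identity. It therefore suffices to bound it from below. Suppose that, along a sequence $\ve\to0$, we have $\|\phi\|_*+|c|=1$ and $\mathcal F'(W,0)(\phi,c)\to0$. We may assume that $A$ and $c$ converge, and we denote the limit of $c$ by $\bar c$.

We have $|h|\le Cw^p$ and $\|\phi-\cG h\|_*\to0$. By interior estimates, along a subsequence, $S_i^{-1}\cdot\cG h$ and $S_i^{-1}\cdot\phi$ converge locally uniformly to a function $\phi_i$ such that
\[
-L_{V_i}\phi_i=\sum_a\bar c_{ia}\,R_i\star z_a^i,\qquad |\phi_i|\le CU,\qquad \int(R_i\star z_a^i)\,\phi_i=0 .
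\]
Here $R_i$ and $V_i$ denote the limiting values. Since $|\phi_i|\le CU$ and $|\Delta\phi_i|\le CU^p$, we have $\phi_i\in\mathcal D^{1,2}(\R^n)$. The functions $R_i\cdot Z_a^i$ form a basis of $\ker L_{V_i}$ dual to the $R_i\star z_a^i$. Testing the equation with them gives $\bar c=0$. Then $\phi_i\in\ker L_{V_i}$, and the integral conditions give $\phi_i=0$.

It follows that $S_i^{-1}\star h\to0$ locally uniformly for each $i$. By Lemma \ref{tail}, $\|\cG h\|_*\to0$. Thus $\|\phi\|_*+|c|\to0$, a contradiction. \qed

\section{The non-linear problem: proofs of Propositions \ref{pnonlin} and \ref{pexp}}\label{nonlin}

\begin{proof}[Proof of Proposition \ref{pnonlin}]
By \eqref{W}, the second part of Lemma \ref{tail} applies to $f_\ve(W)-\sum_if(g_i\cdot Q_i)$, and $\int z_{ia}W\to\int z_a^iQ_i$. Hence $\mathcal F(W,0)\to0$. For $\|\phi\|_*\le1$ we have
\[
|f_\ve'(W+\phi)-f_\ve'(W)|\le C\|\phi\|_*^{\min\{1,p-1\}}w^{p-1},
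\]
so that $\|\mathcal F'(W+\phi,c)-\mathcal F'(W,0)\|\le C\|\phi\|_*^{\min\{1,p-1\}}$. By Proposition \ref{plin}, the map $\mathrm{Id}-\mathcal F'(W,0)^{-1}\mathcal F$ is then a contraction of a ball of fixed small radius about $(W,0)$. Its fixed point is the only zero of $\mathcal F$ in that ball, it lies at distance $o(1)$ from the centre, and $\mathcal F'$ is invertible there. For fixed $\ve$ the map $\mathcal F$ is $C^1$ in $(u,c,A)$, and $W$ and $w$ are continuous in $A$. The implicit function theorem gives the $C^1$ dependence on $A$.
\end{proof}

\begin{proof}[Proof of Proposition \ref{pexp}]
By the equation, $u=u_A$ is $C^1$ in $A$ with values in $H_0^1(\Omega)\cap C(\overline\Omega)$. So $\cI_\ve$ is $C^1$, and $\dot\cI_\ve=\sum_{j,a}c_{ja}\int z_{ja}\dot u$ along any variation of $A$.

We use the coordinates $(\xi_i,\log\la_i,R_i)$. The differential of this change of coordinates and its inverse are uniformly bounded. Fix $i$ and write $\la=\la_i$. A variation of the $i$-th parameters has the form $\frac d{ds}S_ie^{sY}R_i$ with $Y\in\mathfrak g$. Here $Y=e/\la$ if $\xi_i$ moves with unit velocity $e$, $Y=y$ if $\log\la_i$ varies, and $Y\in\mathfrak{so}(n+1)$ if $R_i$ varies.

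Put $v=S_i^{-1}\cdot u$. The numbers $\int z_{ja}u$ do not depend on $A$. Differentiating them gives $\int z_{ja}\dot u=0$ for $j\ne i$, and $\int z_{ia}\dot u=-\int(R_i\star z_a^i)\Lambda_Yv$. Hence
\begin{equation}\label{exact}
\dot\cI_\ve=-\sum_ac_{ia}\int(R_i\star z_a^i)\,\Lambda_Yv .
\end{equation}
We have $v-V_i\to0$ in $C^1_{\rm loc}$. By non-degeneracy there are bounded fields $Y_b$, all coming from variations of the parameters, with $\Lambda_{Y_b}V_i=R_i\cdot Z_b^i$. For these, $\int(R_i\star z_a^i)\Lambda_{Y_b}v=\delta_{ab}+o(1)$. So $d\cI_\ve=0$ implies $c=0$.

To expand \eqref{exact}, fix $r_0>0$ such that the balls $B(\xi_j,2r_0)$ are disjoint and contained in $\Omega$. Let $B=B(\xi_i,r_0)$ and $B'=S_i^{-1}B$. On $B'$ we have
\[
\mu:=-\Delta v=\la^{-\ve\frac{n-2}2}f_\ve(v)+\sum_ac_{ia}R_i\star z_a^i,\qquad |v|\le CU,\qquad|\mu|\le CU^p,
\]
and $\mu-f(V_i)\to0$ locally uniformly. Formula \eqref{exact} becomes
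\begin{equation}\label{poho}
\dot\cI_\ve=\la^{-\ve\frac{n-2}2}\int_{B'}f_\ve(v)\Lambda_Yv-\int_{B'}\mu\,\Lambda_Yv .
\end{equation}
We integrate by parts in the first term. For all our fields $|Y|\le C\la^{-2}$ on $\partial B'$, so the boundary term is $O(\la^{n-1})=o(\ve)$. Since $|\dv Y|\le C(1+|y|)$, we obtain
\begin{equation}\label{first}
\begin{split}
\int_{B'}f_\ve(v)\Lambda_Yv&=\Big(\frac1{p+1}-\frac1{p+1+\ve}\Big)\int_{B'}|v|^{p+1+\ve}\dv Y+o(\ve)\\
&=\frac\ve{(p+1)^2}\int_{\R^n}|V_i|^{p+1}\dv Y+o(\ve).
\end{split}
\end{equation}

For the second term write $v=\Gamma*(\mu1_{B'})+S_i^{-1}\cdot h$ on $B'$, where
\[
h(x)=\int_{\Omega\setminus B}G(x,x')(-\Delta u)(x')\,dx'-\int_BH(x,x')(-\Delta u)(x')\,dx' .
\]
The Newtonian potential contributes nothing to \eqref{poho}. Indeed, after symmetrization its contribution is the integral of $\frac12\mu(y)\mu(y')$ against
\[
(Y(y)-Y(y'))\cdot\nabla\Gamma(y-y')+\frac{\dv Y(y)+\dv Y(y')}{p+1}\,\Gamma(y-y'),
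\]
and this kernel vanishes by \eqref{killing}.

The functions $-\Delta u/\sqrt\ve$ are bounded in $L^1$ and tend to zero uniformly away from the points $\xi_j$. By \eqref{lambda}, their integral near $\xi_j$ is $t_j+o(1)$. Consequently
\begin{equation}\label{hi}
h/\sqrt\ve-h_i\to0\ \text{ in }C^1(\overline B),\qquad h_i:=\sum_{j\ne i}t_jG(\cdot,\xi_j)-t_iH(\cdot,\xi_i).
\end{equation}
With $h$ and $\nabla h$ evaluated at $S_iy$, we have
\[
\int_{B'}\mu\,\Lambda_Yv=\la^{\frac{n-2}2}\int_{B'}\mu\Big(\la Y\cdot\nabla h+\frac{\dv Y}{p+1}\,h\Big).
\]
If $Y=e/\la$, this and \eqref{first} give
\[
\ve^{-1}\dot\cI_\ve=-t_i\,e\cdot\nabla h_i(\xi_i)+o(1)=e\cdot\nabla_{\xi_i}\Psi+o(1).
\]
For the other fields, $\la\int_{B'}|\mu||Y|=O(\la|\log\la|)$. Dominated convergence, \eqref{var} and $\sqrt\ve\,t_i=q(g_i\cdot Q_i)$ then give
\[
\ve^{-1}\dot\cI_\ve=-h_i(\xi_i)\,\dot t_i+\frac d{ds}\ell(g_i\cdot Q_i)+o(1).
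\]
The main part is the derivative of $\Psi+\Theta$, because $-h_i(\xi_i)=(Mt)_i$ and
\[
\ell(g_i\cdot Q_i)=\kappa_i\log t_i+\Theta_{Q_i}(R_i)+\kappa_i\log\sqrt\ve .\qedhere
\]
\end{proof}

\section{Compactness for the reduced energy}\label{compact}

We measure tangent vectors to $X$ by
\[
\|(\dot\xi,\dot t)\|^2=\sum_i\frac{|\dot\xi_i|^2}{d(\xi_i)^2}+\sum_{i<j}\frac{|\dot\xi_i-\dot\xi_j|^2}{|\xi_i-\xi_j|^2}+\sum_i\frac{\dot t_i^2}{t_i^2}.
\]
A curve of finite length stays in a compact subset of $X$. For $\eta\ge0$ put
\[
\Psi_\eta=\Psi-\tfrac\eta2|t|^2,
\]
and write $\kappa(I)=\sum_{i\in I}\kappa_i$.

We use the following standard facts, in which $\asymp$ means that the ratio lies between positive constants. First, by \cite{Zhao} and \cite{Rey},
\begin{equation}\label{green}
G(x,x')\asymp|x-x'|^{2-n}\min\Big\{1,\frac{d(x)d(x')}{|x-x'|^2}\Big\},\qquad H(x,x)\asymp d(x)^{2-n}.
\end{equation}
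Second, $0<H(x,x')\le Cd(x)^{2-n}$, and the gradient estimate for positive harmonic functions gives
\[
|\nabla_xG|\le\frac{CG}{\min\{d(x),|x-x'|\}},\qquad |\nabla_xH|\le\frac{CH}{d(x)} .
\]
Third, when $\Omega$ is blown up at its boundary to a half-space, the rescaled $H$ converges in $C^1_{\rm loc}$ to $\Gamma(x-\bar x')$, where $\bar x'$ is the mirror image of $x'$.

\begin{lemma}\label{PS}
Consider sequences $\eta\to0$ and $(\xi,t)\in X$ with $\|d\Psi_\eta(\xi,t)\|\to0$. Along a subsequence, either $(\xi,t)$ converges in $X$, or $T=\max_it_i\to\infty$ and
\[
\Psi_\eta(\xi,t)=\big(\kappa(I)-\kappa(I^c)\big)\log T+O(1)
\]
for some $I\subset[m]$ with $2\le|I|\le k_0$.
\end{lemma}

\begin{proof}
Write $d_i=d(\xi_i)$. We pass to a subsequence along which all ratios of the quantities $1$, $t_i$, $d_i$, $|\xi_i-\xi_j|$ converge in $[0,\infty]$. Define the positive numbers
\[
a_{ij}=t_it_jG(\xi_i,\xi_j),\qquad b_i=t_i^2(H(\xi_i,\xi_i)-\eta),\qquad e_i=b_i+\sum_{j\ne i}a_{ij},
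\]
and put $N(J)=1+\sum_{i\in J}e_i$. The relation $t_i\partial_{t_i}\Psi_\eta\to0$ reads
\begin{equation}\label{balance}
\sum_{j\ne i}a_{ij}=b_i+\kappa_i+o(1).
\end{equation}
For a bounded tangent vector with $\dot t=0$ we have
\begin{equation}\label{move}
\sum_{i<j}\dot a_{ij}-\frac12\sum_i\dot b_i=o(1).
\end{equation}
Call two distinct indices $i,j$ \emph{close} if $|\xi_i-\xi_j|=o(d_i)$.

\smallskip
\emph{Step 1: close pairs.} Let $i,j$ be close, let $\mathcal C=\{l:|\xi_l-\xi_i|=O(|\xi_i-\xi_j|)\}$, and choose any $l_0\in\mathcal C$. We claim that
\begin{equation}\label{close}
a_{ij}=o\big(N(\mathcal C\setminus\{l_0\})\big).
\end{equation}
Take $\dot\xi_l=\xi_l-\xi_{l_0}$ for $l\in\mathcal C$, and $\dot\xi_l=0$ otherwise. This vector is bounded. For $l,l'\in\mathcal C$ we have $\dot a_{ll'}=-(n-2+o(1))a_{ll'}$. For $l\in\mathcal C$ and $l'\notin\mathcal C$ we have $\dot a_{ll'}=o(a_{ll'})$ and $\dot b_l=o(b_l)$, and these two derivatives vanish if $l=l_0$. Now \eqref{move} gives \eqref{close}.

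\smallskip
\emph{Step 2: no point tends to the boundary.} Suppose that $J=\{i:d_i\to0\}$ is not empty, and put $N=N(J)$. By Step 1, $a_{ij}=o(N)$ for close pairs in $J$. We prove that $e_i=o(N)$ for every $i\in J$. By induction on the order of magnitude of $d_i$, we may assume that $e_l=o(N)$ whenever $d_l=o(d_i)$.

Let $\mathcal C=\{l:d_l\asymp d_i,\ |\xi_l-\xi_i|=O(d_i)\}$. Take $\dot\xi_l=d_i\nabla d(\xi_i)$ for $l\in\mathcal C$, and $\dot\xi_l=0$ otherwise. This vector is bounded. After rescaling by $1/d_i$, it translates the points of $\mathcal C$ along the inner normal of the limiting half-space. Let $l\in\mathcal C$. The half-space formula for $H$ gives $\dot b_l\le-cb_l$. For $\dot a_{ll'}$ there are three cases.
\begin{itemize}
\item If $l'\in\mathcal C$, the same formula gives $\dot a_{ll'}\ge ct_lt_{l'}d_i^{2-n}$. This is at least $c'a_{ll'}$ unless $l,l'$ are close, in which case $a_{ll'}=o(N)$.
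\item Suppose $|\xi_{l'}-\xi_i|/d_i\to\infty$. By \eqref{green}, the rescaled function $G(\cdot,\xi_{l'})/G(\xi_i,\xi_{l'})$ subconverges in $C^1_{\rm loc}$ to a harmonic function comparable to the distance to the boundary of the half-space. Such a function is a multiple of that distance. Thus $\dot a_{ll'}\ge ca_{ll'}$.
\item In the remaining case $d_{l'}=o(d_i)$, and $|\dot a_{ll'}|\le Ca_{ll'}=o(N)$.
\end{itemize}
By \eqref{move}, $\sum_{l\in\mathcal C}e_l=o(N)$, which completes the induction. It follows that $N=1+o(N)$. Hence $e_i\to0$ for $i\in J$, contrary to \eqref{balance}.

From now on $d_i\ge c$, so that $b_i\asymp t_i^2$ and $a_{ij}\ge ct_it_j$. Moreover $a_{ij}/(t_it_j)$ tends to infinity if $i,j$ are close, and is bounded otherwise.

\smallskip
\emph{Step 3: $T$ is bounded.} By \eqref{balance} all $e_i$ are bounded, so $a_{ij}\to0$ for close pairs. By \eqref{balance} again, each $i$ has $a_{ij}\ge c$ for some $j$ not close to $i$. Hence $t_i\ge c$ for all $i$. A close pair would now have $a_{ij}\to\infty$, so there is none. Thus $(\xi,t)$ stays in a compact subset of $X$.

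\smallskip
\emph{Step 4: $T\to\infty$.} Let $I=\{i:t_i\asymp T\}$. For $j\notin I$, \eqref{balance} gives $ct_jT\le Ct_j^2+C$. Since $t_j=o(T)$, we get $t_j\le C/T$ and $e_j\le C$.

All $e_i$ are $O(T^2)$, so by Step 1 no two indices of $I$ are close. In Step 1 we can therefore choose $l_0$ so that $\mathcal C\setminus\{l_0\}\subset I^c$. We conclude that $a_{ij}\to0$ for every close pair. By \eqref{balance}, each $j\notin I$ has $a_{jl}\ge c$ for some $l$ not close to $j$, and so $t_j\asymp1/T$. In particular $j$ is not close to any $i\in I$, since otherwise $a_{ij}\to\infty$. Summing \eqref{balance} over $i$ shows that the quadratic part of $\Psi_\eta$ is bounded. This proves the formula for $\Psi_\eta$.

It remains to bound $|I|$. Along a subsequence, $(\xi_i,t_i/T)_{i\in I}$ converges to $(\bar\xi,\bar t)$, with distinct interior points $\bar\xi_i$ and $\bar t_i>0$. Define $h_i$ as in \eqref{hi} for this limiting configuration. Dividing the relations $t_i\partial_{t_i}\Psi_\eta\to0$ and $\nabla_{\xi_i}\Psi_\eta\to0$ by $T^2$, we find
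\[
h_i(\bar\xi_i)=0,\qquad\nabla h_i(\bar\xi_i)=0\qquad(i\in I).
\]
If a point $\bar\xi_i$ nearest to $\partial\Omega$ were outside $D$, Lemma \ref{sphere} would give $\mathcal B_{\bar\xi_i}h_i>0$. So all $\bar\xi_i$ lie in $D$. The matrix $M(\bar\xi)$ has negative off-diagonal entries and the positive null vector $\bar t$. By the Perron--Frobenius theorem its least eigenvalue is $0$. Therefore $2\le|I|\le k_0$.
\end{proof}

\section{The min-max: proof of Proposition \ref{pcrit}}\label{minmax}

\subsection{A model for the low sublevel sets}
For $\tau\in[0,1]^m$ let $I(\tau)=\{i:\tau_i=1\}$. One should think of $\tau_i=0$ as $t_i=0$, and of $I(\tau)$ as the set of indices for which $t_i$ may be large. Let $\cY=D^m\times[0,1]^m$, and for $\delta\ge0$ let
\[
\cZ^\delta=\Big\{(\xi,\tau)\in\cY:\ \min_i\tau_i=0,\ \text{ or }\ \min_{i\ne j}|\xi_i-\xi_j|\le\delta,\ \text{ or }\ \rho_{I(\tau)}(\xi)\le\delta\Big\}.
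\]
These sets are closed, because $\rho_I$ decreases with $I$. They decrease to $\cZ=\cZ^0$ as $\delta\downarrow0$.

In this subsection $\Omega$ is not contractible. Let $\tilde D\to D$ be the universal cover, with group $\Pi$. If $\Pi\ne1$, let $\F$ be any field. If $\Pi=1$, the theorems of Hurewicz and Whitehead allow us to choose a field $\F$ with $\dim H^*(D;\F)>1$. For a locally closed subset $S$ of $D^j\times[0,1]^l$ we put
\[
\cH^*(S)=H_c^*(\tilde S;\F),
\]
where $\tilde S$ is the preimage of $S$ in $\tilde D^j\times[0,1]^l$, and $H_c^*$ is Alexander--Spanier cohomology with compact supports \cite{Ma}. We use the natural long exact sequence of a closed subset and its open complement, the K\"unneth formula, and continuity under increasing open unions. We also use that the cohomology of the complement of a closed set is the relative cohomology of the pair, which is invariant under proper homotopies of pairs.

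We first study the effect of adding one point, in the manner of Fadell and Neuwirth \cite{FN}. For an open set $P\subset\Conf_j(D)$ let
\[
P_i=\{(\xi,\xi_i):\xi\in P\},\qquad P^+=(P\times D)\setminus(P_1\cup\dots\cup P_j).
\]

\begin{lemma}\label{add}
\begin{enumerate}
\item[(a)] If $\cH^*(P)=0$, then $\cH^*(P^+)=0$.
\item[(b)] Let $j\ge2$, and let $a$ be the lowest degree in which $\cH^*(P)\ne0$. Then each connecting map $\cH^a(P_i)\to\cH^{a+1}(P^+)$ is injective, and $a+1$ is the lowest degree in which $\cH^*(P^+)\ne0$.
\item[(c)] $\cH^*(D)\ne0$ and $\cH^*(\Conf_2(D))\ne0$.
\end{enumerate}
\end{lemma}

\begin{proof}
The closed sets $P_i$ are disjoint, and $\tilde P_i$ is a disjoint union of copies of $\tilde P$ indexed by $\Pi$. We have the exact sequence
\[
\cdots\to\cH^b(P^+)\to\big(\cH^*(P)\otimes\cH^*(D)\big)^b\xrightarrow{\ \mathrm{res}\ }\bigoplus_{i=1}^j\bigoplus_\Pi\cH^b(P)\to\cH^{b+1}(P^+)\to\cdots
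\]
This gives (a). Below degree $a$ the two middle groups vanish. In degree $a$, the source of res is zero if $\Pi$ is infinite, and res is the diagonal embedding of $\cH^a(P)$ if $\Pi$ is finite. In either case res is injective. When $j\ge2$, its image meets each summand $\cH^a(P_i)$ only in zero. This gives (b).

For (c), triangulate $D$. The finitely supported cochains of $\tilde D$ form a bounded complex of free $\F[\Pi]$-modules. If this complex were acyclic it would split, and it would remain acyclic after tensoring with $\F$ over $\F[\Pi]$. The result is the cochain complex of $D$, which is not acyclic. So $\cH^*(D)\ne0$.

Finally take $j=1$ and $P=D$. If $\Pi\ne1$, then res is not onto in the lowest degree. If $\Pi=1$, its source and target have dimensions $\beta^2$ and $\beta$, where $\beta=\dim H^*(D;\F)>1$. In both cases res is not an isomorphism, so $\cH^*(D^+)\ne0$.
\end{proof}

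The next statement is the heart of the proof.

\begin{proposition}\label{twin}
If $\Omega$ is not contractible and $m>2k_0$, then $\cH^*(\cY\setminus\cZ)\ne0$.
\end{proposition}

\begin{proof}
For $j\ge l\ge1$ let $P(l,j)=\{\xi\in\Conf_j(D):\rho_{[l]}(\xi)>0\}$, so that $P(l,j)^+=P(l,j+1)$. We have $P(1,1)=D$, and $P(l,l)=\emptyset$ for $l>k_0$. Let $k\in[k_0]$ be the largest integer with $\cH^*(P(k,k))\ne0$. By Lemma \ref{add},
\begin{equation}\label{top}
\cH^*(P(k,j))\ne0\quad(j\ge k),\qquad \cH^*(P(l,j))=0\quad(j\ge l>k).
\end{equation}

To each $i\in[k]$ we associate the index $i'=m+1-i>k$. For $s=0,\dots,k$ let $O_s$ be the set of $(\xi,\tau)\in D^m\times(0,1]^m$ such that
\[
\xi_{i'}=\xi_i\ \text{ for }i\le s,\qquad \xi_1,\dots,\xi_{m-s}\text{ are distinct},\qquad \rho_{I(\tau)}(\xi)>0 .
\]
Then $O_0=\cY\setminus\cZ$. For $s\ge1$, the set $O_s\cup O_{s-1}$ is locally closed and $O_s$ is closed in it. Let
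\[
A_s=O_s\cap\{I(\tau)\supset[k]\},\qquad B_s=O_s\cap\{I(\tau)=[k]\}\cong P(k,m-s)\times(0,1)^{m-k}.
\]
The set $A_s$ is closed in $O_s$, and $B_s$ is open in $A_s$. Composing the connecting maps from $s$ to $s-1$, for $s=k,\dots,1$, we get a commutative diagram
\[
\begin{array}{ccccc}
\cH^*(O_k)&\longrightarrow&\cH^*(A_k)&\longleftarrow&\cH^*(B_k)\\[2pt]
\big\downarrow&&\big\downarrow&&\big\downarrow\\[2pt]
\cH^{*+k}(O_0)&\longrightarrow&\cH^{*+k}(A_0)&\longleftarrow&\cH^{*+k}(B_0).
\end{array}
\]

\emph{The arrows pointing left are isomorphisms.} The set $A_s\setminus B_s$ has a finite filtration by closed sets whose strata are given by $I(\tau)=J$, with $J\supsetneq[k]$. If $J$ contains some $i'$ with $i\le s$, then $\rho_J=-\infty$ and the stratum is empty. Otherwise, after a permutation of the indices, the stratum is $P(|J|,m-s)\times(0,1)^{m-|J|}$. Its cohomology vanishes by \eqref{top}. Here and below, the $s$ repeated points only replace the covering space by a disjoint union of copies of it, indexed by $\Pi^s$.

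\emph{The right vertical arrow is not zero.} Apart from the factor $(0,1)^{m-k}$, the map $\cH^*(B_s)\to\cH^{*+1}(B_{s-1})$ is a direct sum of copies of the connecting map in Lemma \ref{add}(b), with $P=P(k,m-s)$ and $i=s$. Since $m-s\ge m-k_0\ge2$, it sends the lowest nonzero degree injectively into the lowest nonzero degree. Moreover $\cH^*(B_k)\ne0$ by \eqref{top}.

\emph{The upper left arrow is onto.} On the closed set $\cY_k=\{\xi_{i'}=\xi_i\text{ for }i\le k\}\subset\cY$, consider the map
\[
(\tau_i,\tau_{i'})\mapsto(1,\tau_i\tau_{i'}),\qquad i=1,\dots,k,
\]
which leaves $\xi$ and the other coordinates fixed. It retracts $\cY_k$ onto $\cY_k\cap\{I(\tau)\supset[k]\}$, and it lifts to a proper retraction of the covers. We check that it sends the complement of $O_k$ into the complement of $A_k$. Having a zero coordinate in $\tau$, or a further coincidence in $\xi$, is clearly preserved. Suppose that $\rho_{I(\tau)}(\xi)\le0$, and let $\hat\tau$ be the image of $\tau$. If $I(\tau)$ contains a pair $i,i'$, then so does $I(\hat\tau)$, and $\rho_{I(\hat\tau)}=-\infty$. If not, replacing each $i'\in I(\tau)$ by $i$ gives a subset of $I(\hat\tau)$ with the same value of $\rho$. In both cases $\rho_{I(\hat\tau)}(\xi)\le0$. Thus the retraction induces a right inverse of $\cH^*(O_k)\to\cH^*(A_k)$.

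The three facts show that the composite $\cH^*(O_k)\to\cH^{*+k}(A_0)$ is not zero. It factors through $\cH^{*+k}(O_0)$, which proves the proposition.
\end{proof}

\subsection{The linking}
We call a map of pairs \emph{essential} if it is not homotopic, as a map of pairs, to one with values in the smaller target set. In each of our two settings we choose a compact set $\cY'\subset\cY$ such that, with $\cZ'=\cY'\cap\cZ$,
\begin{equation}\label{ess}
\text{the inclusion }(\cY',\cZ')\to(\cY,\cZ^\delta)\text{ is essential for some }\delta>0.
\end{equation}

For Theorem \ref{main}, take $\cY'=\cY$. Condition \eqref{half} implies $m>2k_0$. By Proposition \ref{twin} and continuity, the map $\cH^*(\cY\setminus\cZ^\delta)\to\cH^*(\cY\setminus\cZ)$ is not zero for small $\delta$. A homotopy of the compact space $\cY$ starting at the identity lifts to a proper homotopy of its cover. This proves \eqref{ess}.

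For Theorem \ref{hole} we use \cite[Corollary 2.1]{dfm}: if $\Sigma$ is a fixed small sphere centred at $0$ and $\delta_0$ is small enough, then $G(x,x')^2>H(x,x)H(x',x')$ for all $x,x'\in\Sigma$. Thus $\rho_I<0$ on $\Sigma^m$ whenever $|I|\ge2$. Choose $d_0$ so that $\Sigma\subset D$, and take $\cY'=\Sigma^m\times\{1\}\times[0,1]^{m-1}$. Then
\[
\cY'\setminus\cZ'\cong\Conf_m(\Sigma)\times(0,1)^{m-1}
\]
is a nonempty manifold without boundary, so $H_c^*(\cY'\setminus\cZ';\mathbb Z_2)\ne0$. Let $\varrho:D\to\Sigma$ be the radial projection from a point of $\omega$. The map
\[
(\xi,\tau)\mapsto\big(\varrho(\xi_1),\dots,\varrho(\xi_m);\,1,\tau_1\tau_2,\tau_3,\dots,\tau_m\big)
\]
retracts $(\cY,\cZ)$ onto $(\cY',\cZ')$, because $\rho_{I(\tau)}\le0$ forces $|I(\tau)|\ge2$. So the restriction $H_c^*(\cY\setminus\cZ;\mathbb Z_2)\to H_c^*(\cY'\setminus\cZ';\mathbb Z_2)$ is onto, and \eqref{ess} follows again by continuity.

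Let $\overline X=\Omega^m\times[0,\infty)^m$. Setting $\Psi_\eta=-\infty$ on $\overline X\setminus X$ defines a continuous function $\overline X\to[-\infty,\infty)$.

\begin{lemma}\label{link}
There is $L>0$ such that, for every small $\eta>0$, there is an essential map
\[
\alpha:(\cY',\cZ')\to(\overline X,\{\Psi_\eta<-L\})
\]
with $\Psi_\eta\circ\alpha<-L-4$ on $\cZ'$. In the setting of Theorem \ref{hole}, $\alpha$ can be taken independent of $\eta$.
\end{lemma}

\begin{proof}
Fix $\delta$ as in \eqref{ess}, and let $0<\eta\le\delta/2$.

\smallskip
\emph{Step 1: a map from $\overline X$ to the model.} For $0\le s\le d_0$ put
\[
\pi_s(x)=x+(s-d(x))_+\nabla d(x),\qquad \sigma(x)=(r+\min\{d(x),d_0\})^{\frac{n-2}2}.
\]
As $s$ increases, only those points of $(\pi_s\xi_1,\dots,\pi_s\xi_m)$ that are nearest to the boundary can move. By Lemma \ref{sphere}, every entry $\sigma(\pi_s\xi_i)\sigma(\pi_s\xi_j)M_{ij}(\pi_s\xi)$ is therefore non-increasing in $s$ while the points remain distinct. Put $\xi_i'=\pi_{d_0}\xi_i\in D$ and $t_i'=t_i\sigma(\xi_i')/\sigma(\xi_i)$. If the $\xi_i'$ are distinct, then
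\begin{equation}\label{sweep}
\langle M(\xi)t,t\rangle\ge\langle M(\xi')t',t'\rangle,\qquad t_i\le t_i'\le Ct_i .
\end{equation}
Define a continuous map $\beta:\overline X\to\cY$ by
\[
\beta(\xi,t)=(\xi',\tau),\qquad \tau_i=\min\big\{1,\big(t_i'(1+|t'|)-1\big)_+\big\}.
\]
Suppose that $\beta(\xi,t)\notin\cZ^\delta$. Then $t_i'>1/(1+|t'|)$ for all $i$, and $t_j'<2/(1+|t'|)$ for $j\notin I(\tau)$. The entries of $M(\xi')$ are bounded in terms of $\delta$, and $\rho_{I(\tau)}(\xi')>\delta$. Hence $\langle M(\xi')t',t'\rangle\ge\delta|t'|^2-C$. By \eqref{sweep},
\[
\Psi_\eta(\xi,t)\ge\tfrac\delta4|t'|^2-C\log(1+|t'|)-C\ge-L
\]
with $L$ independent of $\eta$. Thus $\beta$ maps $\{\Psi_\eta<-L\}$ into $\cZ^\delta$.

\smallskip
\emph{Step 2: a map from the model to $\overline X$.} Let $\cZ_-$ be the compact set $\cY'\cap\{\rho_{I(\tau)}(\xi)\le0\}$. We construct a continuous map $e:\cY'\to[0,\infty)^m$ such that
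\begin{equation}\label{e}
e_i=0\text{ if }\tau_i=0,\qquad e_i>0\text{ if }\tau_i=1,\qquad \langle(M(\xi)-\eta)e,e\rangle\le-c<0\text{ on }\cZ_- .
\end{equation}
The quadratic form may take the value $-\infty$, with the convention $0\cdot\infty=0$.

Given $(\xi^0,\tau^0)\in\cY'$, choose a vector $e^0\ge0$ whose positive entries are exactly those with index in $I(\tau^0)$. If $(\xi^0,\tau^0)\in\cZ_-$, we can and do require $\langle(M(\xi^0)-\eta)e^0,e^0\rangle<0$, since the off-diagonal entries of $M$ are negative. Take a neighbourhood of $(\xi^0,\tau^0)$ on which $\tau_i>0$ for $i\in I(\tau^0)$ and $\tau_i<1$ for $i\notin I(\tau^0)$. Shrink it so that either it misses $\cZ_-$, or the form at $e^0$ is bounded on it by a negative constant.

Let $(\varphi_a)$ be a finite partition of unity subordinate to such neighbourhoods, with vectors $e^a$, and put $e_i=(\sum_a\varphi_a(e_i^a)^2)^{1/2}$. By the Cauchy--Schwarz inequality, $e_ie_j\ge\sum_a\varphi_ae_i^ae_j^a$. Hence
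\[
\langle(M-\eta)e,e\rangle\le\sum_a\varphi_a\langle(M-\eta)e^a,e^a\rangle,
\]
and \eqref{e} follows.

Set $\alpha(\xi,\tau)=(\xi,Te(\xi,\tau))$ with $T$ large. On $\cZ_-$ we have $\Psi_\eta\circ\alpha\le-cT^2/2+C\log T<-L-4$, and on the rest of $\cZ'$ we have $\Psi_\eta\circ\alpha=-\infty$. In the setting of Theorem \ref{hole} we have $\rho_{I(\tau)}<0$ on $\cZ_-$. The construction then works with $\eta=0$, and the resulting map serves for all $\eta$.

\smallskip
\emph{Step 3: the composite.} For large $T$, \eqref{e} shows that $\beta\circ\alpha(\xi,\tau)=(\xi,\hat\tau)$, where $\hat\tau_i=\tau_i$ whenever $\tau_i\in\{0,1\}$. The linear homotopy from $\tau$ to $\hat\tau$ therefore keeps $\cZ'$ inside $\cZ$. By \eqref{ess}, $\beta\circ\alpha$ is essential as a map into $(\cY,\cZ^\delta)$. Hence $\alpha$ is essential.
\end{proof}

\subsection{The deformation}

\begin{proof}[Proof of Proposition \ref{pcrit}]
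Put $L^+=+\infty$ in the setting of Theorem \ref{main}, and $L^+=\max\Psi\circ\alpha$ in that of Theorem \ref{hole}. For sequences with
\begin{equation}\label{range}
-L-5\le\Psi_\eta\le L^++3,
\end{equation}
the second alternative of Lemma \ref{PS} is impossible. Indeed, it gives $\Psi_\eta\to-\infty$ under \eqref{half}, and $|\Psi_\eta|\to\infty$ under the hypothesis of Theorem \ref{hole}.

So the critical points of $\Psi$ with values in this range form a compact set. Let $\mathcal U$ be a relatively compact open neighbourhood of that set in $X$. By the same lemma there is $c_0>0$ such that, for all small $\eta$, we have $\|d\Psi_\eta\|\ge c_0$ at the points of $X\setminus\mathcal U$ satisfying \eqref{range}. Decreasing $c_0$, we also have $|\nabla\Theta_{Q_i}|\ge c_0$ on $\partial K_i$. Choose $\chi\in C_c^\infty(X)$ equal to $1$ near $\overline{\mathcal U}$. Since $X$ is connected, there is a compact connected smooth region $\mathcal N\subset X$ containing $\operatorname{supp}\chi$ in its interior.

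After adding constants, we may assume that $0\le\Theta\le1$ on $K$ and that $\Phi=\Psi+\Theta+\psi$ with $\|\psi\|_{C^1}\le C\gamma$. On $X\times K$ consider
\[
\Phi_\eta=\Psi_\eta+\Theta+\chi\psi .
\]
We fix $\gamma$ so small that $|\chi\psi|\le1$ and $\|d(\chi\psi)\|\le c_0/2$. In particular $-1\le\Phi_\eta-\Psi_\eta\le2$.

Suppose that $\Phi$ has no interior critical point. Then $d\Phi\ne0$ on the whole compact set $\overline{\mathcal U}\times K$. Fix $\eta>0$ so small that $d\Phi_\eta\ne0$ there as well, and that Lemma \ref{link} and the bound by $c_0$ apply. Let $\mathcal S=\{-L-3\le\Phi_\eta\le L^++2\}$, on which \eqref{range} holds.

There is $c>0$ such that each point of $\mathcal S$ has a neighbourhood, contained in $\{\Phi_\eta>-L-4\}$, carrying a smooth vector field $\mathbf v$ with $\|\mathbf v\|\le2$ and $d\Phi_\eta(\mathbf v)\le-c$ which does not point out of $X\times K$. If some $R_i\in\partial K_i$, take $-\nabla\Theta_{Q_i}/|\nabla\Theta_{Q_i}|$. At interior points, take a nearly steepest descent direction; there $\|d\Phi_\eta\|$ is bounded below both over $\overline{\mathcal U}$ and outside it. We patch these fields, and the zero field on the complement of $\mathcal S$, with a partition of unity.

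The resulting field is bounded, so its flow exists for all positive times. The flow does not increase $\Phi_\eta$, and it decreases $\Phi_\eta$ at rate at least $c$ on $\mathcal S$. It is stationary on $\{\Phi_\eta<-L-4\}$, so it extends continuously by the identity to $\overline X\times K$.

Apply this flow to $\alpha(\cY')\times\{R\}$, for any fixed $R\in K$. On this compact set $\Phi_\eta$ is bounded above and does not exceed $L^++2$. After a finite time the whole set lies in $\{\Phi_\eta<-L-2\}\subset\{\Psi_\eta<-L\}$. The image of $\cZ'$ lies in $\{\Phi_\eta<-L-2\}$ at all times. Projecting onto $\overline X$ shows that $\alpha$ is not essential, contrary to Lemma \ref{link}.
\end{proof}

\section{Appendix}

We prove Lemma \ref{sphere} by reflection in a sphere. This is the classical combination of the Kelvin transform and moving planes near the boundary, as in \cite{dFLN}.

Choose $r$ so that $\Omega$ has an exterior tangent ball of radius $2r$ at every boundary point. Let $d(x)\le d_0$, let $x_0$ be the boundary point nearest to $x$, and put
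\[
\nu=\nabla d(x),\qquad z=x_0-r\nu,\qquad s=r+d(x)=|x-z|,\qquad \mathcal C=\Omega\cap B(z,s).
\]
The ball $\overline B(z,r)$ meets $\overline\Omega$ only at $x_0$. Hence $d<d(x)$ on $\Omega\cap\overline B(z,s)\setminus\{x\}$.

The cap $\mathcal C$ lies outside $B(x_0-2r\nu,2r)$, so it lies within distance $C\sqrt{d_0}$ of $x_0$. In a fixed neighbourhood of $x_0$, the signed distance to $\partial\Omega$ increases strictly along the rays from $z$. For $d_0$ small, uniformly in $x$, the inversion $\iota$ in $\partial B(z,s)$ therefore maps $\overline\Omega\cap B(z,s)$ into $\Omega$. Put
\[
v^*(y)=\Big(\frac s{|y-z|}\Big)^{n-2}v(\iota y).
\]
Then $v^*=v$ on the sphere and, if $v$ is smooth near $x$,
\begin{equation}\label{refl}
\partial_\nu(v-v^*)(x)=2\mathcal B_xv .
\end{equation}

Let $x'\ne x$ with $d(x')\ge d(x)$, so that $x'\notin\overline B(z,s)$, and let $v=G(\cdot,x')$. The function $v^*-v$ is superharmonic in $\mathcal C$ and nonnegative on $\partial\mathcal C$, hence nonnegative in $\mathcal C$. It vanishes at $x$, where $\nu$ is the outer normal of $\mathcal C$. By \eqref{refl}, $\mathcal B_xv\ge0$.

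Now let $v=H(\cdot,x)$. Since $x$ lies on the sphere, $\Gamma(\cdot-x)^*=\Gamma(\cdot-x)$, and so $v-v^*=G(\cdot,x)^*-G(\cdot,x)$. This function is harmonic in $\mathcal C$, vanishes on the spherical part of $\partial\mathcal C$, and is positive on $\partial\Omega\cap B(z,s)$. The boundary of each component of $\mathcal C$ meets the latter set. Hence $v-v^*>0$ in $\mathcal C$. Hopf's lemma at $x$ and \eqref{refl} give $\mathcal B_xv<0$. \qed

\end{document}
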